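\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\til}{\widetilde}
\newcommand{\bbar}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Calder\'on problem with partial data and rough coefficients]
{Calder\'on inverse problem with partial data on surfaces with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact connected surface with boundary, we show that the Cauchy data of $\Delta_g+V$ on an
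arbitrary non-empty open subset of the boundary determine the surface, the conformal class of $g$
and the potential. The metric is only bounded and measurable, and $V$ is any complex potential in the
Kato class, for instance in $L^p$ with $p>1$. For real potentials we also allow a bounded measurable
conductivity. This extends the theorem of Astala and P\"aiv\"arinta to partial data and to arbitrary
surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on's problem \cite{Ca} asks whether the coefficients of an elliptic equation can be recovered
from the boundary values and boundary fluxes of its solutions. We study it on a compact connected
smooth surface $M$ with non-empty boundary, orientable or not, for the operator
$L=-\dv_g(\gamma\nabla^g)+V$ associated with the bilinear form
\[Q(u,v)=\int_M\big(\gamma\langle du,dv\rangle_g+Vuv\big)\,{\rm dv}_g .\]
Here $g$ is a measurable metric, bounded above and below by smooth metrics, and $\gamma$ is a positive
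function with $\gamma,\gamma^{-1}\in L^\infty$. Every bounded, uniformly elliptic, symmetric
anisotropic conductivity is described by such a pair. The potential $V$ is in the \emph{Kato class}:
\[\lim_{r\to0}\ \sup_{x\in M}\int_{d(x,y)<r}|V(y)|\log\frac{1}{d(x,y)}\,{\rm dv}_g(y)=0,\]
where $d$ is a smooth Riemannian distance. This class contains $L\log L$, hence $L^p$ for all $p>1$.
For $\Gamma\subset\pl M$ open, the partial Cauchy data space is
\[\mc{C}^\Gamma:=\{(u|_\Gamma,N_u)\,;\ u\in H^1(M),\ Lu=0,\ u=0\text{ on }\pl M\setminus\Gamma\}.\]
The flux $N_u$ is the distribution which sends $\phi\in C_0^\infty(\Gamma)$ to $Q(u,\til\phi)$, where
$\til\phi\in H^1(M)$ has trace $\phi$. For smooth coefficients, it is $\gamma\pl_\nu u$ times the length element.

Consider first \emph{full data}, that is $\Gamma=\pl M$. In planar domains, Bukhgeim \cite{Bu} showed
that the data determine a sufficiently regular potential. This was extended to $V\in L^p$ for $p>2$ in \cite{BIY}, for
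$p>4/3$ in \cite{BTW}, and recently for all $p>1$ by C\^arstea--Wang \cite{CW} and Feizmohammadi
\cite{Fe}. On a known Riemann surface, Ma \cite{Ma} treated $p>4/3$. C\^arstea--Liimatainen--Tzou
\cite{CLT} recovered the surface together with the potential when all coefficients are smooth, the
case $V=0$ being due to Lassas--Uhlmann \cite{LU}. Planar conductivities were recovered by Nachman
\cite{N} in $W^{2,p}$, by Astala--P\"aiv\"arinta \cite{AP} in $L^\infty$, and by
Astala--Lassas--P\"aiv\"arinta \cite{ALP} in the anisotropic $L^\infty$ case.

Much more regularity has been required for \emph{partial data}. Uniqueness of the potential for arbitrary $\Gamma$ was
proved by Imanuvilov--Uhlmann--Yamamoto \cite{IUY} for planar domains and $V\in C^{2,\alpha}$, and by
Guillarmou--Tzou \cite{GT} for a known smooth Riemann surface and real $V\in C^{1,\alpha}$. To our
knowledge the weakest assumption so far is $V\in W^{1,p}$ with $p>2$, in the plane, due to
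Imanuvilov--Yamamoto \cite{IY}. For $L^\infty$ conductivities, \cite{ALP} contains a partial data
theorem in simply connected planar domains, but it uses two sets of measurements: one with the
Dirichlet condition and one with the Neumann condition on $\pl M\setminus\Gamma$.

In the next two statements, $(M_j,g_j,\gamma_j,V_j)$ for $j=1,2$ are as above, and $\Gamma$ is a non-empty open subset of
both $\pl M_1$ and $\pl M_2$, the two copies being identified by a diffeomorphism. A homeomorphism
$F:M_2\to M_1$ is called \emph{conformal} if it is quasiconformal and $F^*g_1$ is a multiple of $g_2$
almost everywhere. If the metrics are smooth, such a map is a smooth diffeomorphism.

\begin{theorem}\label{thmV}
Let $\gamma_1=\gamma_2=1$ and let $V_1,V_2$ be complex potentials in the Kato class. If
$\mc{C}_1^\Gamma=\mc{C}_2^\Gamma$, there is a conformal homeomorphism $F:M_2\to M_1$, equal to the
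identity on $\Gamma$, such that
\[F^*(V_1\,{\rm dv}_{g_1})=V_2\,{\rm dv}_{g_2}.\]
In particular, on a fixed surface $(M,g)$, the space $\mc{C}^\Gamma$ determines $V\in L^p(M)$ for every $p>1$.
\end{theorem}

\begin{theorem}\label{thmC}
Let $\gamma_1,\gamma_2$ be bounded measurable conductivities and let $V_1,V_2$ be real potentials in the Kato
class. If $\mc{C}_1^\Gamma=\mc{C}_2^\Gamma$, there are a conformal homeomorphism $F:M_2\to M_1$, equal
to the identity on $\Gamma$, and a positive function $c\in C^0\cap H^1_{\rm loc}$ on
${\rm int}(M_2)\cup\Gamma$, equal to $1$ on $\Gamma$, such that
\[\gamma_1\circ F=c^2\gamma_2,\qquad Q_1(\phi,\psi)=Q_2\big(c\,(\phi\circ F),\,c\,(\psi\circ F)\big)\]
for all bounded $H^1$ functions $\phi,\psi$ with compact support in ${\rm int}(M_1)\cup\Gamma$.
If $V_1=V_2=0$, then $c=1$ and $\gamma_2=\gamma_1\circ F$.
\end{theorem}

The map $F$ and the factor $c$ are the usual gauges of the problem, namely changes of variables and the
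Liouville transformation. We assume nothing on the topology or on the Dirichlet spectrum. The range
$p>1$ is the whole range for which $Q$ is bounded on $H^1$ for every $V\in L^p$. We make no claim for
general $V\in L^1$, for which even unique continuation fails \cite{KN}. We also leave open the case
where $V$ is complex and $\gamma$ is at the same time merely measurable. Finally, uniqueness can fail
if inputs and observations are placed on disjoint sets \cite{DKN}.

The proof uses neither stationary phase nor boundary determination. As in \cite{LU}, we attach a known
region to $\Gamma$, on which the Green kernels $G_1,G_2$ of the two operators agree. A Carleman
estimate with loss $e^{o(\tau)}$, valid for harmonic weights $\tau\varphi$ with arbitrary critical points, lets us continue
$G_2(x,\cdot)$ from this region as a solution of the \emph{first} equation on all of the first surface except one point
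$F(x)$. This identifies the surfaces, and shows that the value at $x$ of a solution of the second
equation depends only on the germ at $F(x)$ of the corresponding solution of the first. It remains to
show that it depends only on the value at $F(x)$. For Theorem \ref{thmV} we bound the singularity of
the continued kernel, and for Theorem \ref{thmC} we use the argument principle.

Several ideas come from elsewhere. Recognising a point from the values of harmonic functions is the
Poisson embedding of Lassas--Liimatainen--Salo \cite{LLS}. The continuation step is modelled on the
cross theorems for separately analytic functions \cite{JP}; to our knowledge, a kernel solving one
equation in each variable is also used in the preprint \cite{OAI} on smooth metrics in dimension at
least three. Zero-free exponential solutions with subexponential error, and the use of degree
arguments for $L^\infty$ conductivities, go back to \cite{AP}. We include a short proof of the version we need.

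Section \ref{sec2} contains local results and Section \ref{sec3} the Carleman estimates. The surface is
identified in Section \ref{sec4}, the potential in Section \ref{sec5}, and the conductivity in Section \ref{sec6}.

\section{Local solutions on a Riemann surface}\label{sec2}

Throughout, we are in one of two cases:
\[\text{(C)}\quad \gamma=1\text{ and $V$ is complex};\qquad\qquad \text{(R)}\quad V\text{ is real}.\]
We refer to \cite{AIM} for the standard properties of quasiconformal and quasiregular maps.

\subsection{Riemann surfaces}
Let $X$ be a compact connected Lipschitz surface with boundary, carrying coefficients $(g,\gamma,V)$. Let
$\hat X$ be its double, with reflection $x\mapsto x^*$, and extend the coefficients evenly. By the
measurable Riemann mapping theorem, $\hat X$ has an atlas of quasiconformal charts in which $g$ is a
multiple of $|dz|^2$. The transition maps are holomorphic or antiholomorphic, and the reflection is
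$z\mapsto\bar z$ in suitable charts along $\pl X$. From now on, charts, smoothness and harmonic
functions refer to this atlas. Quasiconformal maps preserve $H^1$ and null sets. They are
bi-H\"older, so they also preserve the Kato condition for the measure $V{\rm dv}_g$. In a chart we thus have
\[L=-\dv(\gamma\nabla)+q,\qquad q\,dA=V{\rm dv}_g,\]
where $dA$ is Lebesgue measure and $q$ is in the Kato class. We fix a smooth area form to give a global
meaning to the equation $Lu=m$ and to $L^2$ norms.

A \emph{solution} is an $H^1_{\rm loc}$ solution of $Lu=0$. On a relatively open subset of $X$ we
always include the Dirichlet condition on $\pl X$, so that the odd extension is a solution in $\hat X$.

\subsection{The Schr\"odinger equation in a small disc}
We recall some standard facts, see \cite{AS,CFG}. On a disc $B$ of radius $r$, the Dirichlet Green kernel of
$-\dv(\gamma\nabla)$ is at most $C\log(4r/|z-\zeta|)$ (see \cite{CL}), and
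\[k(B):=\sup_{z\in B}\int_B\log\frac{4r}{|z-\zeta|}\,|q(\zeta)|\,dA(\zeta)\longrightarrow0\quad\text{as }r\to0 .\]
So for small $r$ the potential is a small perturbation on $C(\bar B)$ and, by Schur's test, on
$H_0^1(B)$. A Neumann series then gives the following.
\begin{itemize}
\item For $m\in L^2(B)$ there is $u\in H^1_0(B)$ with $Lu=m$ and $\|u\|_\infty\le C\|m\|_2$.
\item Solutions of $Lu=m\in L^2$ are continuous, and locally bounded in terms of the $L^2$ norms of $u$ and $m$.
\item There is a solution $w$ in $B$ with $|w-1|\le1/4$, which is real in case (R).
\end{itemize}
Moreover $L:H_0^1(X)\to H^{-1}(X)$ is Fredholm of index $0$. Solutions satisfy Caccioppoli's
inequality $\|\nabla u\|_{L^2(B/2)}\le C\sup_B|u|$, with $C$ independent of $r$.

If $w$ is a solution without zeros, then testing its equation against $w\phi\psi$ gives
\begin{equation}\label{liouville}
Q(w\phi,w\psi)=\int\gamma w^2\,\nabla\phi\cdot\nabla\psi\,dA
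\end{equation}
for bounded $H^1$ functions $\phi,\psi$, one of them compactly supported. Hence $u$ is a solution if
and only if $v=u/w$ satisfies $\dv(\gamma w^2\nabla v)=0$. By Morrey's theorem, such a $v$ is H\"older
continuous.

\begin{lemma}\label{localcarl}
Assume {\rm(C)} and let $B$ be a small disc. Let $u\in H^1$ have compact support in $B$, with $Lu=m\in L^2$.

{\rm(i)} For every real harmonic function $\varphi$ on $B$, with $C$ independent of $\varphi$,
\[\|e^{-\varphi}u\|_\infty+\|e^{-\varphi}\nabla u\|_2\le C\|e^{-\varphi}m\|_2 .\]

{\rm(ii)} For $\eta\in(0,1)$ and $\tau\ge1$, we have
$\|e^{-\tau\re z}u\|_\infty\le C_\eta\tau^{\eta-1}\|e^{-\tau\re z}m\|_2$.
\end{lemma}

\begin{proof}
(i) Write $\varphi=\re\Phi$ with $\Phi$ holomorphic, and let $J$ be the operator on $B$ with kernel
$|z-\zeta|^{-1}$. Since $e^{-\Phi}$ commutes with $\db$, $e^{-\bar\Phi}$ commutes with $\pl$, and
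$4\pl\db u=qu-m$, the Cauchy formula gives
\[e^{-\varphi}|\nabla u|\le CJ\big(e^{-\varphi}|qu-m|\big),\qquad
e^{-\varphi}|u|\le CJ\big(e^{-\varphi}|\nabla u|\big).\]
The kernel of $J^2$ is at most $C\log(4r/|z-\zeta|)$. Therefore
$\|e^{-\varphi}u\|_\infty\le Ck(B)\|e^{-\varphi}u\|_\infty+C\|e^{-\varphi}m\|_2$, and the first term on the right can be
absorbed. The gradient bound follows because $J$ is bounded on $L^2$ and $\|J|q|\|_2^2\le Ck(B)\|q\|_1$.

(ii) We use Faddeev's fundamental solution $\frac1{2\pi}\re E_1(-\tau z)$ of $-4\pl\db$, where
$E_1(\zeta)=\int_\zeta^\infty e^{-t}dt/t$. The function $E_1(\zeta)+\log\zeta$ is entire, and
$E_1(\zeta)\sim e^{-\zeta}/\zeta$ at infinity, uniformly for $|\arg\zeta|\le\pi$. Hence
\[e^{-\tau\re z}|u(z)|\le C\int_B\log\Big(1+\frac1{\tau|z-\zeta|}\Big)e^{-\tau\re\zeta}|qu-m|\,dA(\zeta).\]
The term $qu$ is absorbed by the Kato condition. For the other term, use Cauchy--Schwarz and
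$\log(1+t)\le C_\eta t^{1-\eta}$.
\end{proof}

\subsection{The Beltrami equation}
Let $\sigma$ be a positive function on a disc $B$ with $\sigma^{\pm1}\in L^\infty$, and let
$\mu=(1-\sigma)/(1+\sigma)$, so that $|\mu|\le\kappa<1$. A real solution of $\dv(\sigma\nabla v)=0$ has a
conjugate $\til v$, defined up to a constant by $d\til v=\sigma\star dv$. This relation says that $H=v+i\til v$ solves
\begin{equation}\label{belt}
\db H=\mu\,\bbar{\pl H}.
\end{equation}
The solutions of \eqref{belt} form a real vector space containing the complex constants. They are quasiregular, so
non-constant ones obey the argument principle and have non-zero gradient almost everywhere. By the
interior estimates, the oscillation of $\til v$ on a disc is at most $C\sup|v|$, the supremum being taken over the doubled disc.

Let $\db^{-1}$ be the Cauchy transform and $\mc S=\pl\db^{-1}$. Fix $\ell>2$ with
$\kappa\|\mc S\|_{L^\ell\to L^\ell}<1$. Then solutions of \eqref{belt} are in $W^{1,\ell}_{\rm loc}$, and
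$\db^{-1}:L^\ell(B)\to C(\bar B)$ is compact.

\begin{lemma}\label{schauder}
Let $\Theta$ be an entire function whose derivative has no zeros, and set $\omega=\bbar{\Theta'}/\Theta'$. Let
$\Psi_0\in W^{1,\ell}(B)$ and $z_0\in B$. There is $\rho\in L^\ell(B)$, with
$\|\rho\|_\ell\le C\|\nabla\Psi_0\|_\ell$ and $C$ independent of $\Theta$ and $z_0$, such that
\[\Psi=\Psi_0+\db^{-1}\rho-\db^{-1}\rho(z_0)\qquad\text{satisfies}\qquad
\db\Psi=\mu\,\omega(\Psi)\,\bbar{\pl\Psi}\quad\text{in }B.\]
Consequently $\Theta\circ\Psi$ solves \eqref{belt}.
\end{lemma}

\begin{proof}
For $\Psi'\in C(\bar B)$, the equation $\rho=\mu\,\omega(\Psi')\bbar{(\pl\Psi_0+\mc S\rho)}-\db\Psi_0$ has
a unique solution in $L^\ell(B)$ by contraction, because $|\omega|=1$. This solution satisfies the stated bound and
depends continuously on $\Psi'$. The map $\Psi'\mapsto\Psi_0+\db^{-1}\rho-\db^{-1}\rho(z_0)$ is thus continuous on
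$C(\bar B)$ with relatively compact range, and Schauder's theorem gives a fixed point. The last
assertion is the chain rule.
\end{proof}

The next lemma is a Runge theorem for solutions which omit a value.

\begin{lemma}\label{omit}
Let $H\in W^{1,\ell}(B)$ solve \eqref{belt}, and let $\beta\subset\cc$ be a closed half-line with
endpoint $a$. There are solutions $H_n$ of \eqref{belt} in $B$ which omit the value $a$ and converge to $H$
locally uniformly in $B\setminus H^{-1}(\beta)$.
\end{lemma}

\begin{proof}
Choose polynomials $p_n\to-\log(\zeta-a)$, locally uniformly in $\cc\setminus\beta$. Then choose primitives
$R_n$ of $e^{p_n}$ such that $R_n\to\log(\zeta-a)$ there. The entire functions $\Theta_n=a+e^{R_n}$ omit $a$, their
derivatives have no zeros, and $\Theta_n(\zeta)\to\zeta$ locally uniformly in $\cc\setminus\beta$.

Apply Lemma \ref{schauder} with $\Theta_n$, $\Psi_0=H$ and a fixed $z_0$. Along a subsequence,
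$\rho_n\to\rho$ weakly in $L^\ell$, and $\Psi_n\to\Psi$ uniformly and weakly in $W^{1,\ell}$. On the open set
$\{\Psi\notin\beta\}$ we have $\omega_n(\Psi_n)\to1$ locally uniformly, so $\Psi$ solves \eqref{belt} there. Almost everywhere on
$\{\Psi\in\beta\}$ the Jacobian of $\Psi$ vanishes. Hence so does $\nabla\Psi$, because $\Psi$ is quasiregular
as a limit of uniformly quasiregular maps. Thus $\Psi$ solves \eqref{belt} in all of $B$.

Subtracting the equation for $H$ gives $\rho=\mu\bbar{\mc S\rho}$. So $\rho=0$ and $\Psi=H$, and we can take $H_n=\Theta_n\circ\Psi_n$.
\end{proof}

\section{Carleman estimates for harmonic weights}\label{sec3}

\subsection{Exponential growth of solutions}
Let $\tau_n\to\infty$, and let $u_n$ be continuous functions on an open subset of $\hat X$ such that
$\tau_n^{-1}\log|u_n|$ is locally bounded above, uniformly in $n$. The \emph{rate} of the sequence is the upper
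semicontinuous function
\[h(x)=\sup\Big\{\limsup_{n\to\infty}\tau_n^{-1}\log|u_n(x_n)|\,;\ x_n\to x\Big\}\in[-\infty,\infty).\]
If $t$ is continuous and $h\le t$ on a compact set, then $|u_n|\le e^{\tau_n(t+o(1))}$ uniformly on that set.

\begin{proposition}\label{subharm}
The rate of a sequence of solutions on a connected open set is either subharmonic or identically $-\infty$.
\end{proposition}

\begin{proof}
By the viscosity characterisation of subharmonic functions, it suffices to show that $h-t$ has no finite local
maximum at a point where $t$ is smooth and $\pl\db t<0$. Suppose that it has one, at $z=0$.

\emph{Step 1: $dt(0)\ne0$ is impossible.} In that case $t=t(0)+\re\Phi-c_1|z|^2+O(|z|^3)$, with $c_1>0$ and $\Phi$ holomorphic,
$\Phi(0)=0$, $\Phi'(0)\neq0$. We take $\Phi$ as a new coordinate and multiply $u_n$ by
$e^{-\tau_nh(0)}$. This reduces us to
\[h(0)=0,\qquad h(z)\le\re z-c_2|z|^2\quad\text{for }|z|\le3r,\]
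with $c_2>0$ and $r$ small.

In case (C), let $\chi\in C_0^\infty(|z|<2r)$ be equal to $1$ for $|z|\le r$. Lemma \ref{localcarl} and
Caccioppoli's inequality give
\[\|e^{-\tau_n\re z}\chi u_n\|_\infty\le C\|e^{-\tau_n\re z}[L,\chi]u_n\|_2\le e^{-\tau_n(c_2r^2-o(1))},\]
which contradicts $h(0)=0$.

In case (R), pass to a subsequence and choose $z_n\to0$ with $|u_n(z_n)|=e^{o(\tau_n)}$. Taking real or
imaginary parts, we may assume that $u_n$ is real. Let $w$ be a positive solution, $\sigma=\gamma w^2$ and
$v_n=u_n/w$. Let $H_n=v_n+i\til v_n$, normalised by $\til v_n(-r)=0$. Each point of the circle $|z|=r$ is joined
to $-r$ by an arc along which $\re z$ increases. Summing the oscillations of $\til v_n$ over a chain
of small discs along this arc, we find for large $n$
\begin{equation}\label{Hn}
|H_n(z)|\le e^{\tau_n(\re z-c_2r^2/2)}\quad\text{for }|z|=r .
\end{equation}
Set $a_n=H_n(z_n)$, so that $|a_n|\ge e^{-o(\tau_n)}$. Apply Lemma \ref{schauder} in $B=\{|z|<r\}$ with
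$\Theta(\zeta)=a_ne^{\tau_n\zeta}$, $\Psi_0=z-z_n$ and $z_0=z_n$. We obtain functions $\Psi_n$, bounded in $W^{1,\ell}$, such that $\Psi_n(z_n)=0$ and
\[\db\Psi_n=\mu\,e_n\bbar{\pl\Psi_n},\qquad e_n:=(\bar a_n/a_n)\,e^{-2i\tau_n\im\Psi_n}.\]
Since $\bbar{\pl\Psi_n}=\db\Psi_n-2i\,\db\im\Psi_n$, this equation can be rewritten as
\[\rho_n=\db\Psi_n=-2i\sum_{k\ge1}\mu^ke_n^k\,\db\im\Psi_n .\]
For fixed $k$, the functions $e_n^k\,\db\im\Psi_n=(-2ik\tau_n)^{-1}\db(e_n^k)$ are bounded in $L^\ell$ and tend to
$0$ as distributions, hence weakly in $L^\ell$. The series converges geometrically in $L^\ell$, uniformly in $n$. So
$\rho_n\to0$ weakly, and $\Psi_n\to z$ uniformly on $\bar B$.

By \eqref{Hn}, the zero-free solution $a_ne^{\tau_n\Psi_n}$ of \eqref{belt} is larger in modulus than $H_n$ on $\pl B$
for large $n$. The argument principle shows that $a_ne^{\tau_n\Psi_n}-H_n$ has no zero in $B$. But it vanishes
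at $z_n$, a contradiction.

\emph{Step 2: $dt(0)=0$ is impossible.} We use a translation argument familiar from the theory of viscosity solutions. We
may assume that $t$ is a quadratic polynomial with invertible Hessian, and that the maximum is strict.
For small $\xi$, the maximum of $h-t(\cdot-\xi)$ over a fixed small closed disc is attained in the
interior. By Step 1 it is attained at $\xi$, the only critical point of $t(\cdot-\xi)$. Hence
$h(z)\le h(\xi)+C|z-\xi|^2$ for all small $z$ and $\xi$, so $h$ is constant near $0$. Then $t$ has a local
minimum at $0$, which contradicts $\pl\db t<0$.
\end{proof}

For a constant sequence $u_n=u$, the rate is $0$ on the support of $u$ and $-\infty$ elsewhere. We
therefore recover unique continuation.

\begin{coro}\label{ucp}
A solution on a connected open set which vanishes on a non-empty open subset vanishes identically.
\end{coro}

\subsection{Harmonic weights and approximation}
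Fix a coordinate disc $\{|z|\le2\}$ in ${\rm int}(X)$, and write $D_s=\{|z|<s\}$ and $D=D_1$. For real
$b\in C(\pl D)$, let $Pb$ be the harmonic function on $X\setminus\bar D$ with boundary value $b$ on $\pl D$ and
Neumann condition on $\pl X$. Its even extension is harmonic on the connected surface
$\hat Y=\hat X\setminus(\bar D\cup\bar D^*)$.

\begin{lemma}\label{weights}
The functions $Pb$ separate the points of $X\setminus D$. A real harmonic function near a point of
${\rm int}(X)\setminus\bar D$ is, near that point, a uniform limit of functions $Pb$.
\end{lemma}

\begin{proof}
Remove from $\hat X$ the centres of $D$ and $D^*$. By the Runge theorem \cite{Mal}, a harmonic function near
finitely many disjoint closed discs in this open surface is, on these discs, a uniform limit of functions harmonic on the
whole open surface. Apply this to even data and take even parts.
\end{proof}

For the rest of the section, assume that $L:H_0^1(X)\to H^{-1}(X)$ is invertible. Its inverse $G$ is symmetric
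for the bilinear pairing, and bounded from $L^2(X)$ to $C(X)$. We write $u^f=Gf$ for $f\in C_0^\infty(D)$.

\begin{lemma}\label{runge}
Let $S\subset{\rm int}(X)\setminus\bar D$ be a finite union of disjoint, smoothly embedded closed discs.
Every solution $u$ near $S$ is a limit of functions $u^f$, locally uniformly in ${\rm int}(S)$. In particular, at each point of
${\rm int}(X)\setminus\bar D$ some $u^f$ is non-zero.
\end{lemma}

\begin{proof}
Suppose that $m\in L^2(S)$ annihilates all the $u^f$. Then $Gm$ vanishes in $D$, hence in the connected set
$X\setminus S$. Thus $Gm$ is an admissible test function for $u$, and $\int mu=Q(Gm,u)=0$. This gives approximation in
$L^2(S)$, and local boundedness concludes.
\end{proof}

\subsection{The Carleman estimates}

\begin{proposition}\label{carleman}
Let $s\in(1,2)$ and $\eps>0$, and let $\mc B\subset C(\pl D;\rr)$ be compact. There is $C>0$ such that
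\[\sup_{X\setminus D}e^{-\tau Pb}|u|\le Ce^{\eps\tau}\|e^{-\tau Pb}Lu\|_2\]
for all $\tau\ge0$, all $b\in\mc B$, and all $u\in H^1_0(X)$ with $Lu\in L^2$ and $u=0$ in $D_s$.
\end{proposition}

\begin{proof}
For bounded $\tau$, this follows from the boundedness of $G$. So if the estimate fails, there are
$\tau_n\to\infty$, $b_n\to b$ and $u_n$ with
\[\sup e^{-\tau_nPb_n}|u_n|=1,\qquad \|e^{-\tau_nPb_n}Lu_n\|_2\le e^{-\eps\tau_n}.\]
Extend $u_n$ oddly and $\varphi=Pb$ evenly. The rate $h$ of $(u_n)$ satisfies $h\le\varphi$ on $\hat Y$, and
the closed subset $\{h=\varphi\}$ of $\hat Y$ is not empty.

Let $x$ be a point of this subset, and let $B\subset\hat Y$ be a small disc around $x$ on which $\varphi$ oscillates by less than $\eps/4$. Solve
$Lu_n'=Lu_n$ in $B$ with $|u_n'|\le Ce^{\tau_n(\varphi(x)-\eps/2)}$. Since $\varphi(x)-\eps/2<\varphi$ in
$B$, the rate $h'$ of the solutions $u_n-u_n'$ satisfies $h'\le\varphi$, with equality exactly where
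$h=\varphi$. By Proposition \ref{subharm} and the strong maximum principle, $h'=\varphi$ in $B$.

Thus $\{h=\varphi\}$ is also open, and equals $\hat Y$. This is absurd, since $h=-\infty$ in $D_s\setminus\bar D$.
\end{proof}

In case (C) there is no loss, and there is a gain away from the critical points.

\begin{proposition}\label{sharp}
Assume {\rm(C)}, and fix $s\in(1,2)$ and $\varphi=Pb$. For $\tau\ge1$ and $u$ as in Proposition \ref{carleman},
\begin{equation}\label{sharp1}
\|e^{-\tau\varphi}u\|_\infty+\|e^{-\tau\varphi}\nabla u\|_2\le C\|e^{-\tau\varphi}Lu\|_2 .
\end{equation}
If $x\in{\rm int}(X)\setminus\bar D$, $d\varphi(x)\ne0$ and $\eta\in(0,1)$, then in a fixed neighbourhood of $x$
\begin{equation}\label{sharp2}
e^{-\tau\varphi}|u|\le C\tau^{\eta-1}\|e^{-\tau\varphi}Lu\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
We work on $\hat X$. Choose $\psi\in C^\infty(\hat X;\rr)$ strictly subharmonic in $\hat Y$, and for $\lambda>0$ set
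\[\|u\|_\Omega=\|e^{\lambda\psi-\tau\varphi}u\|_{L^\infty(\Omega)}+\|e^{\lambda\psi-\tau\varphi}\nabla u\|_{L^2(\Omega)}.\]
Near each point of $\hat X\setminus(D_s\cup D_s^*)$, we can write $\psi=\psi_0+c_1|z|^2+O(|z|^3)$ with $\psi_0$
harmonic and $c_1>0$. For small $r$ we have $\psi-\psi_0\le2c_1r^2$ on $B=\{|z|<r\}$, and
$\psi-\psi_0\ge3c_1r^2$ for $2r\le|z|\le3r$. Let $\chi\in C_0^\infty(|z|<3r)$ be equal to $1$ for $|z|\le2r$.
Lemma \ref{localcarl}(i), applied to $\chi u$ with the harmonic weight $\tau\varphi-\lambda\psi_0$, gives
\[\|u\|_B\le Ce^{-\lambda c_1r^2}\|u\|_{\hat X}+C_\lambda\|e^{-\tau\varphi}Lu\|_2,\]
with $C$ independent of $\lambda$ and $\tau$. Summing over a finite cover by such discs and then fixing
$\lambda$ large, we obtain \eqref{sharp1}.

For \eqref{sharp2}, choose a chart centred at $x$ in which $\varphi=\varphi(x)+\re z$. Apply Lemma
\ref{localcarl}(ii) to $\chi u$, and bound $[L,\chi]u$ by \eqref{sharp1}.
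\end{proof}

\section{Identifying the surface}\label{sec4}

From now on $\mc C_1^\Gamma=\mc C_2^\Gamma$, and both operators are in case (C) or both are in case (R).

\subsection{Reduction to interior data}
Let $I\subset\Gamma$ be a finite union of disjoint closed arcs. Attach to $M_j$ a Euclidean half-disc along each arc,
in the same way for $j=1,2$, and call $X_j$ the resulting Lipschitz surface. Let $E$ be the union of
the open half-discs, and choose a Euclidean coordinate in one of them such that $\bar D_2\subset E$. We use the
Euclidean area form on $D_2$. On $E$ we take $\gamma=1$ and $V=V_0$, with $V_0\in C_0^\infty(D;\rr)$ to be
chosen.

Let $u_1\in H_0^1(X_1)$ satisfy $L_1u_1=f\in C_0^\infty(D)$. Its restriction to $M_1$ is a solution with trace
supported in $I$, so there is a solution on $M_2$ with the same Cauchy data. Since traces and fluxes
match along $I$, gluing this solution to $u_1|_E$ gives $u_2\in H_0^1(X_2)$ with $L_2u_2=f$. The same holds with the indices exchanged.

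Choose $V_0$ so as to minimise $\dim\ker L_1$ in $H_0^1(X_1)$. We claim that this dimension is $0$. Otherwise,
let $(e_i)$ be a basis of the kernel. By Corollary \ref{ucp}, there is $V'\in C_0^\infty(D;\rr)$ with
$\int V'e_1^2\ne0$. By Lyapunov--Schmidt reduction and the symmetry of $Q_1$, for small $t$ the kernel of
$L_1+tV'$ is isomorphic to the kernel of a matrix $t(\int V'e_ie_k)_{i,k}+O(t^2)$. This matrix is not zero for
small $t\ne0$, which contradicts minimality.

So $L_1$ is invertible. By the gluing, an element of $\ker L_2$ vanishes in $E$, hence everywhere, and $L_2$ is
invertible too. With the notation of Section \ref{sec3} on each surface, we conclude that
\begin{equation}\label{data}
u_1^f=u_2^f\ \text{ in }E,\qquad\text{for all } f\in C_0^\infty(D).
\end{equation}

\subsection{Continuation of the Green kernel}
For $x\in X_2\setminus\bar D$, define
\[Z(x)=\{y\in X_1\setminus D\,;\ P_1b(y)=P_2b(x)\text{ for all }b\}.\]
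By Lemma \ref{weights}, this set has at most one point and does not meet $\pl D$.

\begin{proposition}\label{continuation}
There is a unique solution $K_x$ of $L_1K_x=0$ in $X_1\setminus Z(x)$ such that
\begin{equation}\label{repr}
u_2^f(x)=\int_DK_xf\qquad\text{for all }f\in C_0^\infty(D).
\end{equation}
If $S\subset X_1\setminus Z(x)$ is compact, then $K_{x'}$ is bounded on $S$, uniformly for $x'$ near $x$.
\end{proposition}

\begin{proof}
By unique continuation, it suffices to construct $K_{x}$ near $S$, with the uniform bound, when $S$ is the complement of a small
disc (or half-disc) around $Z(x)$. If $Z(x)$ is empty we take $S=X_1$.

By compactness, and since $b$ may be replaced by $-b$, there are $\eps>0$ and $b_1,\dots,b_N$ such that the sets
\[U_i=\{y\in X_1\setminus D\,;\ P_1b_i(y)-P_2b_i(x)>4\eps\}\]
cover $S\setminus D$. This remains true when $x$ is moved slightly, and all the constants below are
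uniform under such a move. Let $\mc B$ be the convex hull of the $b_i$. Choose $\delta>0$ small, so that
$x\notin\bar D_{1+4\delta}$ and $|P_1b-P_2b|\le\eps$ on $A:=D_{1+4\delta}\setminus\bar D_{1+\delta}$ for all
$b\in\mc B$. Let $\chi\in C_0^\infty(D_{1+3\delta})$ be equal to $1$ on $D_{1+2\delta}$.

We apply Proposition \ref{carleman} on $X_2$ to $(1-\chi)u_2^f$. The function $u_2^f$ is harmonic in
$A$, so the weighted Caccioppoli inequality gives
\begin{equation}\label{cacc}
\|e^{-\tau P_2b}[L_2,\chi]u_2^f\|_2\le C(1+\tau)\|e^{-\tau P_2b}u_2^f\|_{L^2(A)}.
\end{equation}
Using \eqref{data} and the choice of $\delta$, we obtain for $\tau\ge0$ and $b\in\mc B$
\[|u_2^f(x)|\le Ce^{\tau(P_2b(x)+2\eps)}\|e^{-\tau P_1b}u_1^f\|_{L^2(A)} .\]
By the Hahn--Banach theorem, there is $m_{\tau,b}\in L^2(A)$ such that, for all $f$,
\begin{equation}\label{HB}
u_2^f(x)=\int_Am_{\tau,b}\,u_1^f,\qquad \|e^{\tau P_1b}m_{\tau,b}\|_2\le Ce^{\tau(P_2b(x)+2\eps)}.
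\end{equation}
Set $W_{\tau,b}=G_1m_{\tau,b}$. By the symmetry of $G_1$, all these functions satisfy \eqref{repr}. They therefore agree in
$D$, and in $D_{1+\delta}$ by unique continuation.

We can thus apply Proposition \ref{carleman} on $X_1$, with the weight $-P_1b$, to the difference of two of them. If
$|\tau-\tau'|\le1$ and $\|\tau b-\tau'b'\|_\infty\le2\max_i\|b_i\|_\infty$, then \eqref{HB} and the maximum principle for $P_j$ give
\begin{equation}\label{step}
|W_{\tau,b}(y)-W_{\tau',b'}(y)|\le Ce^{-\tau(P_1b(y)-P_2b(x)-3\eps)},\qquad y\in X_1\setminus D.
\end{equation}
It follows that $W_{n,b_i}$ converges uniformly on $U_i$ as $n\to\infty$, with a uniformly bounded limit. By
\eqref{HB}, $L_1W_{n,b_i}=m_{n,b_i}$ tends to $0$ in $L^2(U_i)$, so the limit is a solution.

Let $y\in U_i\cap U_k$. Then $P_1b(y)-P_2b(x)>4\eps$ for every $b$ in the segment $[b_i,b_k]$. Dividing this segment into $n$ equal
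parts and using \eqref{step} on each, we get $|W_{n,b_i}(y)-W_{n,b_k}(y)|\le Cne^{-\eps n}$. The limits
therefore agree on the overlaps. Together with the common value on $D_{1+\delta}$, they define $K_x$.
\end{proof}

\subsection{The conformal map}

\begin{proposition}\label{surface}
There is a conformal homeomorphism $F:X_2\to X_1$, equal to the identity on $E$, such that
$P_1b\circ F=P_2b$ for all $b$ and $Z(x)=\{F(x)\}$. If $S\subset{\rm int}(X_2)\setminus\bar D$ is compact and $N$ is a
neighbourhood of $F(S)$, then
\begin{equation}\label{local}
\sup_S|u_2^f|\le C\sup_N|u_1^f|\qquad\text{for all }f\in C_0^\infty(D).
\end{equation}
\end{proposition}

\begin{proof}
Let $x\in{\rm int}(X_2)\setminus\bar D$. If $Z(x)$ were empty, then $K_x\in\ker L_1=\{0\}$. So $u_2^f(x)$ would vanish for all
$f$, contrary to Lemma \ref{runge}.

By Lemma \ref{weights}, the maps $x\mapsto(P_jb(x))_b$ are
topological embeddings of the compact spaces $X_j\setminus D$. By what we have just proved, by density and by
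symmetry, they have the same image. This defines a homeomorphism $F:X_2\setminus D\to X_1\setminus D$ with
$P_1b\circ F=P_2b$, which is the identity on $\pl D$.

By Lemma \ref{weights} again, $F$ pulls back local harmonic functions to harmonic functions. If $\zeta$ is a chart of $X_1$, then both
$\zeta\circ F$ and its square are harmonic. Hence $\pl(\zeta\circ F)\,\db(\zeta\circ F)=0$ and $F$ is conformal,
up to $\pl X_2$ by reflection.

Next, take a chart of $X_1$, a small $r$, and $x$ such that $F(x)\in\{|z|<r\}$. Let $\chi\in C_0^\infty(|z|<3r)$ be equal to $1$
for $|z|\le2r$, with $|\nabla\chi|\le C/r$. By \eqref{repr} and the equations satisfied by $u_1^f$ and $K_x$,
\[u_2^f(x)=Q_1\big((1-\chi)K_x,u_1^f\big)-Q_1\big(K_x,(1-\chi)u_1^f\big)
=\int\gamma_1\nabla\chi\cdot\big(u_1^f\nabla K_x-K_x\nabla u_1^f\big)\,dA .\]
Caccioppoli's inequality yields, with $C$ independent of $r$, $x$ and $f$,
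\begin{equation}\label{green}
|u_2^f(x)|\le C\sup_{r\le|z|\le4r}|K_x|\ \sup_{|z|\le4r}|u_1^f| .
\end{equation}
Combined with the uniform bound in Proposition \ref{continuation} and a covering of $S$, this proves \eqref{local}.

Finally, suppose that $x\in E\setminus\bar D$ and $F(x)\ne x$. By Lemma \ref{runge} there are $f_n$ such that $u_1^{f_n}\to0$
uniformly near $F(x)$ and $u_1^{f_n}(x)\to1$. This contradicts \eqref{data} and \eqref{local}. So $F$ is the
identity on $E\setminus D$, and we extend it by the identity on $D$.
\end{proof}

The map $F$ restricts to a conformal homeomorphism $M_2\to M_1$ which is the identity on $I$. By the reflection
principle, a conformal automorphism of $M_2$ which fixes a boundary arc pointwise is the identity. Hence two choices of
$I$ having an arc in common give the same map. Since $I$ can be chosen to contain any given point of $\Gamma$,
the map $F$ is the identity on $\Gamma$. The same remark shows that $F$ is the identity when
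$(M_1,g_1)=(M_2,g_2)$.

We now use $F$ to identify $X_1$ and $X_2$ with a single surface $X$, on which $P_1=P_2=P$. We write
$\Omega={\rm int}(X)\setminus\bar D$, which is a connected open set.

\section{Identifying the potential}\label{sec5}

In this section we are in case (C).

\begin{lemma}\label{mild}
Let $x\in\Omega$ and $\eta\in(0,1/2)$. In a chart centred at $x$, we have $|K_x(z)|\le C|z|^{-2\eta}$ near $0$.
\end{lemma}

\begin{proof}
Let $\varphi=Pb$ with $\varphi(x)=0$ and $d\varphi(x)\ne0$. We repeat the construction in the proof of Proposition
\ref{continuation}, using Proposition \ref{sharp} instead of Proposition \ref{carleman}. By \eqref{sharp2} and \eqref{cacc}, for $n\ge1$,
\[|u_2^f(x)|\le Cn^\eta\|e^{-n\varphi}u_1^f\|_{L^2(A)}.\]
So there are $m_n\in L^2(A)$ with $\|e^{n\varphi}m_n\|_2\le Cn^\eta$, such that $W_n=G_1m_n$ is equal to $K_x$ in
$D_{1+\delta}$. Proposition \ref{sharp} with the weight $-\varphi$ gives
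\[|W_{n+1}-W_n|\le Cn^\eta e^{-n\varphi}\ \text{ on }X\setminus D,\qquad
|W_{n+1}-W_n|\le Cn^{2\eta-1}e^{-n\varphi}\ \text{ near }x.\]
By the first bound, $W_n$ converges to a solution on $\{\varphi>0\}$. Every component of this set meets $\pl D$, by the
maximum principle, so the limit is $K_x$ by unique continuation. By the second bound,
\[|K_x(y)|\le C+C\sum_{n\ge1}n^{2\eta-1}e^{-n\varphi(y)}\le C\varphi(y)^{-2\eta}\]
for $y$ near $x$ with $\varphi(y)>0$.

By Lemma \ref{weights}, we can choose four such weights $\varphi_i$ whose differentials at $x$ are close to $\pm d\re z$ and
$\pm d\im z$. Then $\max_i\varphi_i(z)\ge|z|/2$ near $0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmV}]
Let $x\in\Omega$ and suppose that $u_1^f(x)=0$. The quotient of $u_1^f$ by a zero-free local solution is H\"older
continuous, so $u_1^f=O(|z|^\alpha)$ for some $\alpha>0$. By \eqref{green} and Lemma \ref{mild},
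$|u_2^f(x)|\le Cr^{\alpha-2\eta}$ for all small $r$. Taking $2\eta<\alpha$, we get $u_2^f(x)=0$. Both
$f\mapsto u_j^f(x)$ are non-zero linear forms, so there is $c(x)\ne0$ with
\[u_2^f(x)=c(x)u_1^f(x)\qquad\text{for all }f.\]

Near a given point of $\Omega$, choose $f_0$ such that $w_1=u_1^{f_0}$ is close to $1$, and set $w_2=u_2^{f_0}$.
Then $c=w_2/w_1$ is continuous and in $H^1_{\rm loc}$. For every $f$, the function $v=u_1^f/w_1=u_2^f/w_2$
satisfies
\[\dv(w_1^2\nabla v)=0,\qquad \dv(c^2w_1^2\nabla v)=0.\]
Testing these equations against $c^2\phi$ and $\phi$ respectively, we find $\nabla c\cdot\nabla v=0$ almost
everywhere. By Lemma \ref{runge} and Caccioppoli's inequality, this holds for every local solution $v$ of the first equation.

On a disc $B$ of radius $r$ with fixed centre, take the solution $v$ with the same boundary values as a real linear function $l$.
Since $w_1$ is continuous, the energy estimate gives $\|\nabla v-\nabla l\|_{L^2(B)}=o(r)$. Hence
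\[\int_B|\nabla c\cdot\nabla l|\,dA\le o(r)\|\nabla c\|_{L^2(B)}.\]
Thus $\nabla c=0$ at every common Lebesgue point of $\nabla c$ and $|\nabla c|^2$. As $c=1$ on $E\setminus\bar D$, we get $c=1$ on
$\Omega$. Subtracting the equations for $u_1^f=u_2^f$ gives $(q_1-q_2)u_1^f=0$ for all $f$, and so $q_1=q_2$ by
Lemma \ref{runge}.
\end{proof}

\section{Identifying the conductivity}\label{sec6}

In this section we are in case (R), and all sources $f$ are real. Let $\mc O$ be the set of points of $\Omega$ near which
there is a continuous function $c$ such that
\begin{equation}\label{O}
u_2^f=c\,u_1^f\ \text{ for all }f,\qquad \gamma_1=c^2\gamma_2\ \text{ almost everywhere}.
\end{equation}
By Lemma \ref{runge} the function $c$ is unique, and by \eqref{O} $|c|$ is bounded below on $\mc O$. The set $\mc O$ is open, and it contains
$E\setminus\bar D$, where $c=1$. We shall show that every $x_0\in\Omega\cap\pl\mc O$ belongs to $\mc O$, so that $\mc O=\Omega$.

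\subsection{The local transfer operator}
Choose $f_0$ such that $w_1=u_1^{f_0}$ does not vanish at $x_0$, and set $w_2=u_2^{f_0}$. Since $w_2=cw_1$ on $\mc O$,
we also have $w_2(x_0)\ne0$. In a chart centred at $x_0$, choose concentric discs
$B'\Subset B\Subset B_1\Subset B_2$ such that $w_1w_2$ has no zeros on $\bar B_2$ and $\pl B$ contains a point $p\in\mc O$. Set
$\sigma_j=\gamma_jw_j^2$, so that $\sigma_1=\sigma_2$ on $\mc O\cap B_2$.

Let $v$ be a real solution of $\dv(\sigma_1\nabla v)=0$ in a disc contained in $B_2$. By Lemma \ref{runge}, it is a locally uniform limit of
functions $u_1^{f_n}/w_1$. By \eqref{local}, the functions $u_2^{f_n}/w_2$ converge locally uniformly to a solution $Tv$ of
$\dv(\sigma_2\nabla\,\cdot\,)=0$, which does not depend on the choice of the $f_n$. The operator $T$ is linear and commutes with
restriction. It satisfies $T1=1$ and $Tv=v$ on $\mc O$. Moreover $\sup_S|Tv|\le C\sup_N|v|$ whenever $N$ is a neighbourhood of a compact
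set $S$.

Denote by \eqref{belt}$_j$ the Beltrami equation associated with $\sigma_j$. If $H$ solves \eqref{belt}$_1$ in $B_1$, let $\mc TH$
be the solution of \eqref{belt}$_2$ with real part $T\re H$ and with $\mc TH(p)=H(p)$. Fix a disc
$U\subset\mc O\cap B_1$ centred at $p$. Since $\sigma_1=\sigma_2$ on $U$, we have $\mc TH=H$ on $U$. The oscillation
estimate for conjugates then gives
\begin{equation}\label{Tloc}
\sup_S|\mc TH|\le C\sup_N|H|
\end{equation}
whenever $S\subset B_1$ is compact, connected and meets $U$, and $N\subset B_1$ is a neighbourhood of $S$.
Finally, let $\Sigma$ be the closed arc obtained by removing from $\pl B$ a small open arc around $p$ whose closure is in $U$.

\begin{lemma}\label{hull}
Let $H$ solve \eqref{belt}$_1$ in $B_2$, and let $R=\sup_\Sigma\max(|H|,|\mc TH|)$. For each $x\in B$, the point $\mc TH(x)$
lies in the convex hull of $H(x)$ and the disc $\{|\zeta|\le R\}$.
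\end{lemma}

\begin{proof}
Suppose that $a=\mc TH(x)$ does not. Then there is a form $l(\zeta)=\re(\bar\theta\zeta)$, with $|\theta|=1$, such that
$l(a)>\max\big(l(H(x)),R\big)$.

As $H$ is open or constant, the function $l\circ H$ obeys the minimum principle. So the component of
$\{l\circ H<l(a)\}\cap\bar B$ which contains $x$ meets $\pl B$. Hence there is a path $\pi\subset\bar B$ from $x$ to $\pl B$ on which $l\circ H<l(a)$.
The set $H(\pi\cup\Sigma)$ is then disjoint from the half-line $\beta=a+\theta[0,\infty)$. By Lemma \ref{omit}, there are solutions $H_n$ of
\eqref{belt}$_1$ in $B_1$ which omit $a$ and converge to $H$ uniformly near $\pi\cup\Sigma$. Each component of $\pi\cup\Sigma$ meets $U$, so
\eqref{Tloc} shows that $\mc TH_n\to\mc TH$ uniformly near $\pi\cup\Sigma$.

For large $n$, both $H_n$ and $\mc TH_n$ map $\Sigma$ into the half-plane $\{l<l(a)\}$, and they are equal on
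$\pl B\setminus\Sigma$. They thus have the same winding number around $a$ along $\pl B$. This number is zero because $H_n$ omits
$a$. By the argument principle, $\mc TH_n$ omits $a$ in $B$.

On the other hand, $\mc TH$ takes the value $a$ at $x$, and it is not constant since $|a|>R$. The argument principle on a small circle around $x$ shows that $\mc TH_n$ takes the
value $a$ near $x$ for large $n$. This is a contradiction.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $v_0$ be a real solution of $\dv(\sigma_1\nabla v_0)=0$ near $\bar B'$. Choose disjoint small compact connected neighbourhoods $S'$ of $\bar B'$
and $S''$ of $\Sigma$. By Lemma \ref{runge}, there are real solutions $v_n$ in $B_2$ which tend uniformly to $v_0$ on $S'$
and to $0$ on $S''$.

We normalise the conjugate of each solution $v$ in $B_2$ so that it vanishes at a fixed point of $\Sigma$. The linear form
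$v\mapsto\til v(x_0)$ is either continuous for the norm $\sup_{S'\cup S''}|v|$, or has dense kernel for this norm. In both cases we can
choose the $v_n$ so that $\til v_n(x_0)$ converges. Then $H_n=v_n+i\til v_n$ tends to $0$ uniformly near $\Sigma$, and converges uniformly on $B'$ to a
solution $H_0$ of \eqref{belt}$_1$ with real part $v_0$. By \eqref{Tloc} and Lemma \ref{hull},
\begin{equation}\label{segment}
\mc TH_n(x)=t_n(x)H_0(x)+o(1),\qquad 0\le t_n(x)\le1,
\end{equation}
uniformly for $x\in B'$.

The real part of the left side tends to $Tv_0(x)$, so $|Tv_0(x)|\le|v_0(x)|$. Applying this to the solution
$v_0-v_0(x)$ and using $T1=1$, we obtain $Tv_0=v_0$ in $B'$ for every $v_0$. In particular $u_2^f=(w_2/w_1)u_1^f$ in $B'$ for all $f$.

Now take $v_0$ positive and not constant. The real part of \eqref{segment} shows that $t_n(x)\to1$, so $\mc TH_n\to H_0$ pointwise and boundedly in
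$B'$. By the interior estimates, $H_0$ also solves \eqref{belt}$_2$. This means that $\sigma_1\nabla v_0=\sigma_2\nabla v_0$. Since $\nabla v_0\ne0$
almost everywhere, $\sigma_1=\sigma_2$ in $B'$. Thus \eqref{O} holds in $B'$ with $c=w_2/w_1$, and $x_0\in\mc O$.

We have proved that $\mc O=\Omega$. The function $c$ is continuous, in $H^1_{\rm loc}$, has no zeros, and equals $1$ on $E\setminus\bar D$. It is therefore
positive. Near each point of $\Omega$ we have $w_2=cw_1$ and $\gamma_1w_1^2=\gamma_2w_2^2$. So \eqref{liouville} and a partition of unity give
$Q_1(\phi,\psi)=Q_2(c\phi,c\psi)$ for bounded $H^1$ functions with compact support in $\Omega$. The contributions of $E$ to the two sides are equal,
so the identity also holds for the forms on $M_1$ and $M_2$, for supports reaching the interior of $I$. The function $c=(\gamma_1/\gamma_2)^{1/2}$ does not depend
on $I$, and the statement follows by varying $I$.

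Finally, suppose that $V_1=V_2=0$. Then $1$ is a solution of both equations in $\Omega$. By the identity just proved, $c$ is a solution of the second one. As
$c-1$ vanishes in $E\setminus\bar D$, Corollary \ref{ucp} gives $c=1$.
\end{proof}

\end{document}
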